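\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\MSOi}{\ensuremath{\mathrm{MSO}_1}}
\newcommand{\MSOii}{\ensuremath{\mathrm{MSO}_2}}
\newcommand{\CMSO}{\ensuremath{\mathrm{CMSO}}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\sm}{\setminus}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rw}{rw}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\link}{link}

\title{\bfseries Definable Grids Determine the Complexity of\\ Monadic Second-Order Model-Checking}
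\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monadic second-order model-checking is tractable on graphs of bounded tree-width or clique-width. Lower bounds of Kreutzer and Tazari, and of Ganian et al., cover subgraph-closed classes whose tree-width exceeds every power of $\log n$. Between these two ranges there are both easy and hard classes, and width does not tell them apart.

We identify a property that does, for arbitrary graph classes. A sentence of counting monadic second-order logic can be evaluated on every vertex-labeled $n$-vertex graph in time $2^{g^{O(1)}}n^{O(1)}$, where $g$ is the order of the largest grid that formulas of bounded length define in labelings of this graph. Assuming that 3-colourability needs circuits of size $2^{n^{\Omega(1)}}$, this is optimal on every single graph, up to the polynomial in the exponent. Hence a class admits quasi-polynomial model-checking if and only if all grids definable in it have poly-logarithmic order. No closure, sparsity or constructibility condition is needed. The same characterization holds for \MSOii\ without counting.

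The core of the proof is unconditional. We show that the number of logical types across a cut is at most exponential in a polynomial of $g$ and the rank of the cut.
\end{abstract}

\section{Introduction}

Courcelle's theorem~\cite{Cou90} says that the properties expressible in monadic second-order logic with vertex- and edge-set quantifiers (\MSOii) can be tested in linear time on graphs of bounded tree-width. Courcelle, Makowsky and Rotics~\cite{CMR00} proved a counterpart for dense graphs. If only vertex sets are quantified (\MSOi), then bounded clique-width, or equivalently bounded rank-width~\cite{OS06}, suffices for polynomial time. Both theorems allow labeled inputs and modular counting. We write \CMSO\ for \MSOi\ with modular counting.

On which graph classes, exactly, is such a meta-theorem available? The known running times are towers of exponentials in the width, and the height of the tower grows with the sentence. They therefore give nothing once the width reaches a fixed iterate of $\log n$. The known lower bounds for general classes start only at poly-logarithmic width. This paper answers the question at the poly-logarithmic scale on which those lower bounds are formulated. Precise definitions follow in Section~\ref{sec:prelim}.

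\subsection{Related prior work}

Makowsky and Mari\~no~\cite{MM03} proved hardness for classes of unbounded tree-width that are closed under topological minors. Grohe~\cite{Gro08} conjectured that closure under subgraphs is enough when the tree-width is not poly-logarithmically bounded. Kreutzer~\cite{Kre12} and Kreutzer and Tazari~\cite{KT10} proved versions of this conjecture for \MSOii, under density and constructibility assumptions. Our starting point is the following result for labeled graphs.

\begin{theorem}[Ganian, Hlin\v en\'y, Langer, Obdr\v z\'alek, Rossmanith and Sikdar~\cite{GHLORS14}]
Let $\cG$ be closed under subgraphs. Suppose that for all $c>1$ and all $k$, it contains a graph of tree-width at least $k$ with $O(2^{k^{1/c}})$ vertices. Then \MSOi\ model-checking on $\cG$, with a suitable fixed set of vertex labels, is not in XP unless the non-uniform Exponential-Time Hypothesis fails.
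\end{theorem}

Amarilli, Bourhis and Senellart~\cite{ABS16} later derived bounds of this kind from the polynomial grid theorem of Chekuri and Chuzhoy~\cite{CC16}. For dense graphs, Courcelle and Oum~\cite{CO07} showed that \CMSO\ defines arbitrarily large grids in every class of unbounded rank-width.

None of these results is a characterization, and no bound on the width in terms of $n$ can be one. There are tractable subgraph-closed classes of almost logarithmic tree-width~\cite{MM03,KT10}. On the other hand, the counting technique of~\cite{MST02} lets a fixed formula address the columns of a grid whose length is a fixed tower of its height. So labeled grids with $\log\log\log n$ rows and $n$ columns are already hard.

The towers in Courcelle's theorem are necessary in the worst case~\cite{FG04}, and Lokshtanov et al.~\cite{LPSXZ26} have recently determined them almost exactly. Smaller bounds are known for particular parameters, such as vertex cover number~\cite{Lam12} and tree-depth~\cite{GH15}. For \emph{first-order} logic on hereditary classes, the tractable classes are now known to be those in which no formula encodes all graphs~\cite{DMT26}. We know of no earlier result of this kind for monadic second-order logic.

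\subsection{New contribution}

We measure a graph by what formulas can define in it.

\begin{definition}\label{def:gamma}
The \emph{grid capacity} $\gamma_N(G)$ is the largest $g$ such that some \CMSO\ interpretation of size at most $N$ produces the $g\times g$ grid from some vertex labeling of $G$.
\end{definition}

A definable $g\times g$ grid can hold any instance of 3-colourability on $g$ vertices, so large grid capacity causes hardness. Our main result is that nothing else does.

\begin{theorem}[proved as Theorem~\ref{thm:alg}]\label{thm:algI}
There is an algorithm with the following property. For every \CMSO\ sentence $\varphi$ there are constants $N$ and $c$ such that the algorithm evaluates $\varphi$ on every labeled $n$-vertex graph $G$ in time
\[ 2^{(\gamma_N(G)+1)^c}\cdot n^{O(1)} . \]
\end{theorem}

\begin{theorem}[proved as Theorem~\ref{thm:main}]\label{thm:mainI}
Assume that, for some $\varepsilon>0$ and all large $g$, 3-colourability of $g$-vertex graphs needs circuits of size $2^{g^\varepsilon}$. The following are equivalent for every graph class $\cG$.
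\begin{enumerate}[a)]
\item Every \CMSO\ sentence can be evaluated on labeled graphs from $\cG$ in quasi-polynomial time.
\item For every $N$, the grid capacity $\gamma_N$ is poly-logarithmically bounded on $\cG$.
\item For every interpretation, the graphs it produces from $n$-vertex graphs of $\cG$ have rank-width poly-logarithmic in $n$.
\end{enumerate}
\end{theorem}

The complexity assumption is used only to derive b) and c) from a). Both theorems also hold for \MSOii\ without counting, with condition c) omitted (Theorem~\ref{thm:mso2}). They differ from the earlier work in three ways.
\begin{enumerate}[(I)]
\item They give a necessary \emph{and} sufficient condition. The upper and lower bounds match, up to a polynomial in the exponent, on each individual graph (Proposition~\ref{prop:lower}).
\item The class is arbitrary. It may be dense, and it need not be closed under any operation.
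\item The algorithm does not look for grids and does not know $N$ or $c$. It is the usual dynamic programming over a rank-decomposition, restricted to the types that occur in the input, in the spirit of~\cite{KLR11}. What is new is its analysis.
\end{enumerate}
That analysis rests on the following statement, which replaces the tower by a single exponential.

\begin{theorem}[proved as Theorem~\ref{thm:types}]
Fix the number of set variables and a modulus. There are $N$ and $c$ such that, in every graph $G$, the colourings of a vertex set $X$ of cut-rank $\rho$ have at most $2^{(\gamma_N(G)+1+\rho)^c}$ different types over the rest of $G$.
\end{theorem}

\paragraph*{Paper organization}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:key} outlines the proof and develops the tools for defining grids. Section~\ref{sec:types} proves the bound on types, and Section~\ref{sec:main} derives the main theorem. Section~\ref{sec:ext} treats edge-set quantification and polynomial time, and Section~\ref{sec:width} discusses width measures. Section~\ref{sec:concl} states what remains open.

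\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and rank-width}

Graphs are finite and simple. Throughout, $G$ is a graph with vertex set $V$ and $n=|V|\ge1$, and $M$ is its adjacency matrix over $\mathrm{GF}(2)$. We put $\exp_0(x)=x$ and $\exp_{i+1}(x)=2^{\exp_i(x)}$. A function on graphs is \emph{poly-logarithmically bounded} on a class if it is at most $(2+\log n)^c$ there for some $c$. \emph{Quasi-polynomial} means at most $2^{(2+\log n)^c}$ for some $c$.

The \emph{cut-rank} of $X\subseteq V$ is $\rho(X)=\rk M[X,V\sm X]$. Two vertices of $X$ are in the same \emph{class of $X$} if they have the same neighbours outside $X$. There are at most $2^{\rho(X)}$ classes. We use the standard inequality (see~\cite{OS06})
\begin{equation}\label{eq:rank}
\rk M[R_1,C_1]+\rk M[R_2,C_2]\ \ge\ \rk M[R_1\cup R_2,C_1\cap C_2]+\rk M[R_1\cap R_2,C_1\cup C_2].
\end{equation}
It shows that the symmetric function $\rho$ is submodular. In particular, each of $X\cup Y$, $X\cap Y$ and $X\sm Y$ has cut-rank at most $\rho(X)+\rho(Y)$, and
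\begin{align}
\rho(X\sm Y)+\rho(Y\sm X)&\le\rho(X)+\rho(Y),\label{eq:posi}\\
\rho(X\cap Y)+\rho(X\sm Y)&\le\rho(X)+2\rho(Y).\label{eq:cut}
\end{align}
For~\eqref{eq:cut}, add submodularity to $\rho(X\sm Y)\le\rho(X\cup Y)+\rho(Y)$. For disjoint $A,B$ and for $S\subseteq X$, let
\[
\kappa(A,B)=\min\{\rho(Y):A\subseteq Y\subseteq V\sm B\},\qquad
\kappa_X(S)=\min\{\rho(Y):S\subseteq Y\subseteq X\}.
\]

A \emph{rank-decomposition} is a rooted binary tree with leaf set $V$. Its width is the maximum of $\rho(V_y)$, where $V_y$ is the set of leaves below the node $y$. The \emph{rank-width} $\rw(G)$ is the least possible width.

\begin{theorem}[Oum and Seymour~\cite{OS06}; see also~\cite{Oum17}]\label{thm:OS}
Given $G$ and $k$, one can in time $2^{O(k)}n^{O(1)}$ either find a rank-decomposition of width at most $3k+1$ or conclude that $\rw(G)>k$.
\end{theorem}

A \emph{tangle of order $\theta\ge2$} is a family $\cT$ of sets of cut-rank less than $\theta$ with three properties. It contains $Y$ or $V\sm Y$ whenever $\rho(Y)<\theta$. No three of its members, repetitions allowed, cover $V$. It contains no set $V\sm\{v\}$.

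\begin{theorem}[Robertson and Seymour~\cite{RS91}; see also~\cite{GGRW06,Oum17}]\label{thm:dual}
If $\rw(G)\ge\theta\ge2$, then $G$ has a tangle of order $\theta$.
\end{theorem}

\subsection{Logic and interpretations}

A \emph{labeling} $\lambda$ of $G$ assigns a set of vertices to each of finitely many label symbols. Formulas of \MSOi\ use adjacency, equality, labels, membership, and quantifiers over vertices and vertex sets. The logic \CMSO\ adds the atoms $|X|\equiv i\pmod m$. We write moduli in unary. The transitive closure of a definable relation is definable in \MSOi.

An \emph{interpretation} $I$ is a pair of formulas $\alpha(x),\beta(x,y)$, and its \emph{size} is their total length. The graph $(G,\lambda)^I$ consists of the vertices satisfying $\alpha$, and distinct $u,v$ are adjacent in it if $\beta(u,v)\vee\beta(v,u)$ holds. By substitution, a formula about $(G,\lambda)^I$ translates into a formula about $(G,\lambda)$. Hence for all $I$ and $N$ there is $N'$ with
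\begin{equation}\label{eq:compose}
\gamma_N\big((G,\lambda)^I\big)\le\gamma_{N'}(G)\qquad\text{for all $G$ and $\lambda$.}
\end{equation}
We always take $N$ large enough that $\gamma_N(G)\ge1$.

\paragraph*{Tameness}
Our proofs construct finitely many formulas, whose lengths \emph{never depend on $G$ or on the order of the grid}. They depend only on two constants $s,m$ fixed in Section~\ref{sec:types} and on the formulas given in the hypotheses. We call a relation on $V$ \emph{definable} if such a formula defines it under some labeling. For $g\ge2$, we call $G$ \emph{$g$-tame} if $\gamma_N(G)<g$, where the constant $N$ exceeds the sizes of all interpretations that we construct.

Thus a lemma about $g$-tame graphs says: for every bound on the formulas in its hypothesis, there is $N$ such that the conclusion holds whenever $\gamma_N(G)<g$. Constants in $O(\cdot)$ may depend on $s$ and $m$. Since $g\ge2$, constant factors can be absorbed in $g^{O(1)}$. We fix $b=3g^2$.

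\subsection{The complexity assumption}

The \emph{subexponential circuit hypothesis} (SCH) says that there is $\varepsilon>0$ such that, for all sufficiently large $g$, every circuit deciding 3-colourability of $g$-vertex graphs has size at least $2^{g^\varepsilon}$.

The exponent is weaker than in the non-uniform Exponential-Time Hypothesis (ETH)~\cite{IPZ01,GHLORS14}, but hardness is required at all large input lengths. This is the price of allowing arbitrary classes, whose hard graphs may occur only at sporadic sizes. Remark~\ref{rem:dense} gives the version for the usual non-uniform ETH.

\section{Key Technical Concepts}\label{sec:key}

\paragraph*{Proof outline}
Suppose that a set of small cut-rank has very many types. We have to define a large grid. We do so by giving \emph{addresses} to many disjoint sets, in such a way that a formula can test two addresses for equality.

Sets that are connected to each other with rank $r$ can compare numbers up to $r$. Each level of a definable nested family raises the number of available addresses by one exponential. Now a set of cut-rank $O(r)$ has at most a tower of $r$ many types. So a set with more types is attached to the rest of the graph with rank $r$, and a slightly higher tower of $r$ provides all the addresses we need.

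It remains to find nested families of constant height and polynomial branching, using formulas that do not depend on the width. Section~\ref{sec:types} does this one level at a time. Either there are many definable parts that each have many types, and we recurse in all of them at once, or there are many parts of pairwise distinct types, and we order them by their types.

\subsection{Comparing numbers across a graph}

The first lemma combines Oum's linking theorem~\cite{Oum05} with the use of parity in~\cite{CO07}. We include its short proof.

\begin{lemma}\label{lem:link}
There is a \CMSO\ formula $\link(A,B)$ that holds for disjoint sets $A,B$ if and only if $\kappa(A,B)\ge|A|$.
\end{lemma}

\begin{proof}
The formula says that, for some $S\subseteq V\sm(A\cup B)$, the rows of $M[A\cup S,B\cup S]$ are linearly independent. That is, for every nonempty $R\subseteq A\cup S$, some vertex of $B\cup S$ has an odd number of neighbours in $R$.

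Suppose that $S$ exists, and let $A\subseteq Y\subseteq V\sm B$. Deleting the rows $S\sm Y$ and the columns $S\cap Y$ lowers the rank by at most $|S|$ and leaves a submatrix of $M[Y,V\sm Y]$. So $\rho(Y)\ge|A|$.

Conversely, let $\kappa(A,B)\ge|A|$. Call a pair $(S,U)$ of disjoint subsets of $V\sm(A\cup B)$ \emph{good} if
\[
\rk M[A\cup S\cup Y,\ B\cup S\cup(U\sm Y)]\ge|A|+|S|\qquad\text{for all }Y\subseteq U.
\]
The pair $(\emptyset,V\sm(A\cup B))$ is good. Let $(S,U)$ be good and $v\in U$. We claim that $(S,U\sm\{v\})$ or $(S\cup\{v\},U\sm\{v\})$ is good. Otherwise they are violated by sets $Y_1$ and $Y_2$, and the two ranks sum to at most $2(|A|+|S|)-1$. Apply~\eqref{eq:rank} to these two submatrices. Its right-hand side consists of the ranks for $(S,U)$ at $Y_1\cup Y_2\cup\{v\}$ and at $Y_1\cap Y_2$, so it is at least $2(|A|+|S|)$. This proves the claim. Repeating it gives a good pair $(S,\emptyset)$, as required.
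\end{proof}

For a tangle $\cT$ of order $\theta$, let $\mu(S)$ be the least cut-rank of a member of $\cT$ containing $S$, and let $\mu(S)=\theta$ if there is no such member. Call $S$ \emph{independent} if $\mu(S)=|S|$. The matroid in the next lemma is the tangle matroid of~\cite{GGRW06}.

\begin{lemma}\label{lem:matroid}
The function $\mu$ is the rank function of a matroid of rank $\theta$. For disjoint independent sets $A$ and $B$, the formula $\link(A,B)$ holds if and only if $|A|\le|B|$.
\end{lemma}

\begin{proof}
Clearly $\mu$ is monotone and $\mu(V)=\theta$. The empty set and all singletons lie in $\cT$, so $\mu(\emptyset)=0$ and $\mu(\{v\})\le1$. Submodularity for $S_1,S_2$ is immediate if one of them has $\mu=\theta$. Otherwise take minimizers $Y_1,Y_2\in\cT$. Every subset of $Y_1\cup Y_2$ of cut-rank less than $\theta$ lies in $\cT$, since its complement covers $V$ together with $Y_1$ and $Y_2$. Hence
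\[
\mu(S_1\cap S_2)+\mu(S_1\cup S_2)\le\rho(Y_1\cap Y_2)+\rho(Y_1\cup Y_2)\le\mu(S_1)+\mu(S_2).
\]

If $\link(A,B)$ holds, then $|A|\le\kappa(A,B)\le|B|$. Conversely, let $|A|\le|B|$, and let $A\subseteq Y\subseteq V\sm B$ with $\rho(Y)<|A|$. Then $Y$ or $V\sm Y$ lies in $\cT$, contradicting the independence of $A$ or of $B$.
\end{proof}

\subsection{Hierarchies and addresses}

\begin{definition}
A \emph{hierarchy of height $0$} is a nonempty vertex set, called a \emph{leaf}. A \emph{hierarchy of height $j+1$} consists of $b$ hierarchies of height $j$ on pairwise disjoint vertex sets, and its vertex set is their union. The \emph{nodes of level $i$} are the vertex sets of the sub-hierarchies of height $i$. A hierarchy is \emph{definable} if, for every $i$, the relation of lying in a common node of level $i$ is definable.
\end{definition}

The encoding of numbers by nested sets in the next proof is familiar from~\cite{FG04}. Here the numbers at the bottom are compared through a tangle.

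\begin{lemma}\label{lem:address}
Let $h\ge1$ be a constant, and let $\exp_{h-1}(r)\ge g^2$. Suppose that $G$ has a tangle and a definable hierarchy of height $h$ in which every leaf $S$ has $\mu(S)\ge r$. Then $G$ is not $g$-tame.
\end{lemma}

\begin{proof}
An \emph{addressing} consists of labels $P_0,\dots,P_{h-1}$ such that $S\cap P_0$ is independent for every leaf $S$. The address of $S$ is $|S\cap P_0|$. For $1\le i<h$, the address of a node of level $i$ is the set of addresses of those children that meet $P_i$.

Put $a_0=\min(r,b)$ and $a_{i+1}=\min(2^{a_i},b)$. Let $\mathcal A_0=\{1,\dots,a_0\}$, and let $\mathcal A_{i+1}$ be a family of $a_{i+1}$ subsets of $\mathcal A_i$. By induction, a node of level $i$ can be given any address in $\mathcal A_i$ by choosing the labels inside it. For leaves this holds because $\mu$ is a matroid rank function. For higher nodes it holds because there are $b\ge|\mathcal A_{i-1}|$ children. We have $a_{h-1}\ge g^2$.

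Equality of the addresses of two distinct nodes of the same level is definable, even if the two addresses come from different addressings. For leaves, apply $\link$ in both directions and use Lemma~\ref{lem:matroid}. For higher nodes, say that each marked child of either node has the same address as some marked child of the other.

Identify the vertices of the $g\times g$ grid with distinct elements of $\mathcal A_{h-1}$. There are $b=3g^2$ nodes of level $h-1$, so we can reserve one for each vertex and one for each edge of the grid. We use two addressings. The node of a grid vertex $u$ gets address $u$ in the first. The node of an edge $uv$ gets address $u$ in the first and $v$ in the second. Mark one vertex in each vertex node, and mark the edge nodes by another label. Declare two marked vertices adjacent if some edge node carries both their addresses. This defines the grid.
\end{proof}

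\subsection{Neighbourhoods and rank-width of tame graphs}

We need two quantitative forms of the theorem of Courcelle and Oum. A \emph{definable matrix} is the matrix over $\mathrm{GF}(2)$ of a definable binary relation, restricted to some set of rows and some set of columns. The first step of the next proof is the minimal-minor argument used for dense matroids, as in~\cite{GW03}.

\begin{lemma}\label{lem:rows}
There is an integer $d=O(g^8)$ such that, in a $g$-tame graph, every definable matrix of rank $x$ has at most $dx+1$ distinct rows. In particular,
\begin{equation}\label{eq:classes}
\text{every set $X\subseteq V$ has at most $d\rho(X)+1$ classes.}
\end{equation}
\end{lemma}

\begin{proof}
Suppose that there are more than $dx$ distinct nonzero rows. Consider pairs $(C,Q)$ of sets of rows such that the rows of $Q$ are distinct and nonzero modulo the span of $C$, and $|Q|>d\delta$, where $\delta$ is the dimension spanned by $Q$ modulo $C$. Such a pair exists with $C=\emptyset$. Choose one with $\delta$ least, and compute modulo the span of $C$ from now on.

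For $e\in Q$, let $\tau(e)$ be the number of pairs $\{f,f'\}\subseteq Q$ with $f+f'=e$. These pairs are disjoint and avoid $e$. Move $e$ to $C$ and discard one row from each pair. This lowers $\delta$ by one and $|Q|$ by $\tau(e)+1$. By minimality, $|Q|-\tau(e)-1\le d(\delta-1)<|Q|-d$. Hence $\tau(e)\ge d$ for all $e\in Q$.

Since $\sum_{i\ge0}2^{-i/2}<4$, there is $i\ge0$ for which the set
\[ Q_i=\{e\in Q:2^id\le\tau(e)<2^{i+1}d\} \]
has at least $2^{-i/2}|Q|/4$ elements. Form $W\subseteq Q$ by including each row independently with probability $\pi=(2^{i+2}d)^{-1/2}\le1/2$. Let $F$ consist of those $e\in Q_i\sm W$ for which exactly one of the $\tau(e)$ pairs lies in $W$. For $e\in Q_i$ we have $1/4\le\tau(e)\pi^2<1/2$, so
\[
\Pr[e\in F]\ge(1-\pi)\,\tau(e)\pi^2\,(1-\tau(e)\pi^2)\ge1/16 .
\]
Therefore $\mathbb E|F|\ge(\sqrt d/32)\,\mathbb E|W|$. Fix an outcome with $W\ne\emptyset$ and $|F|\ge(\sqrt d/32)|W|$.

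Regard each $e\in F$ as an edge joining its unique pair in $W$. We obtain a simple graph on $W$ of average degree at least $\sqrt d/16$. For an absolute constant $c$, every graph of average degree at least $ct^2$ contains a subdivision of $K_t$~\cite{BT98,KS96}. So for a suitable $d=O(g^8)$, our graph contains a subdivision of the $g\times g$ grid.

Its incidence relation is definable. Indeed, $f+f'=e$ holds if and only if, for some $C'\subseteq C$, every column has an even number of ones in the rows $C'\cup\{e,f,f'\}$. Label the edges and the branch vertices of the subdivision. Join two branch vertices if a path of labeled edges connects them without passing through another branch vertex. This defines the grid, contrary to tameness.
\end{proof}

Put $\ell=bd+1$ and $D=g^2(d\ell+1)$.

\begin{lemma}\label{lem:far}
Let $G$ be $g$-tame with a tangle, and let $\psi$ be a definable relation. There are no $\ell$ sets of the form $F_x=\{y:\psi(x,y)\}$ with $\mu(F_x\sd F_{x'})\ge D$ for every two of them.
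\end{lemma}

\begin{proof}
Suppose that there are. Call two vertices equivalent if they belong to the same ones of these $\ell$ sets, and call the equivalence classes \emph{atoms}. By Lemma~\ref{lem:rows} for the transposed matrix, there are at most $d\ell+1$ atoms. Each $F_x\sd F_{x'}$ is a union of atoms, so by subadditivity it contains an atom with $\mu\ge g^2$.

Thus the atoms with $\mu\ge g^2$ distinguish the $\ell$ sets. Keeping one column from each such atom leaves $\ell$ distinct rows. By Lemma~\ref{lem:rows} there are at least $(\ell-1)/d=b$ such atoms. Any $b$ of them form a definable hierarchy of height $1$. This contradicts Lemma~\ref{lem:address} with $r=g^2$.
\end{proof}

\begin{proposition}\label{prop:rw}
Every $g$-tame graph has rank-width at most $g^{O(1)}$.
\end{proposition}

\begin{proof}
Put $\Delta=4D\ell$ and $\theta=2\ell\Delta+\ell$. By Theorem~\ref{thm:dual}, it suffices to derive a contradiction from a tangle $\cT$ of order $\theta$.

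Label an independent set $Z$ of size $2D$, and call a set $S$ \emph{large} if $\link(Z,S\sm Z)$ holds. If $\mu(S)\ge4D$, then $S\sm Z$ contains an independent set of size $2D$, so $S$ is large by Lemmas~\ref{lem:link} and~\ref{lem:matroid}. If $\mu(S)<D$, take $Y\in\cT$ with $S\subseteq Y$ and $\rho(Y)<D$. Then $|Y\cap Z|<D$ by independence. So $\rho(Y\sm Z)<2D$, and $S$ is not large.

Write $N(u)$ for the neighbourhood of $u$. Let $K$ be a maximal vertex set such that $N(c)\sd N(c')$ is large for all distinct $c,c'\in K$. By Lemma~\ref{lem:far}, $|K|<\ell$. Every $u\in V$ is \emph{near} some $c\in K$, in the sense that $N(u)\sd N(c)$ is not large. Draw an arc $u\to v$ if $v\in N(u)\sd N(c)$ for some $c\in K$ near $u$. This digraph is definable. Let $W^+$ denote a set $W$ together with its out-neighbours. Then $\mu(\{u\}^+)\le\Delta$ for every $u$.

We construct vertices $u_1,\dots,u_\ell$ and sets $W_1,\dots,W_\ell$. With $R_j=W_1^+\cup\dots\cup W_j^+$ and $R_0=\emptyset$, they will satisfy:
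\begin{itemize}
\item $W_j$ avoids $R_{j-1}$, contains $u_j$, and is reachable from $u_j$ by arcs inside $W_j$;
\item $D\le\mu(W_j^+\sm R_{j-1})\le2\Delta$.
\end{itemize}
Suppose that the first $j-1$ sets are built, and put $R=R_{j-1}$. There is $R'\in\cT$ with $R\subseteq R'$ and $\rho(R')\le2(\ell-1)\Delta$. For $u\notin R$, let $Q(u)$ be the set of vertices reachable from $u$ by directed paths avoiding $R$.

We claim that $\mu(Q(u))\ge D$ for some $u\notin R$. Let $Y$ be any union of sets $Q(u)$. Then $Y^+\subseteq Y\cup R'$, so outside $Y\cup R'$ the row of each vertex of $Y$ agrees with the row of a vertex of $K$. Hence $\rho(Y\cup R')\le\ell+\rho(R')<\theta$. Add the sets $Q(u)$ to $R'$ one at a time. We start in $\cT$ and end with $V\notin\cT$. So at some step $Y\cup R'\in\cT$, while the complement of $Y\cup Q(u)\cup R'$ is in $\cT$. A member of $\cT$ containing $Q(u)$ would cover $V$ together with these two sets. Thus $\mu(Q(u))=\theta$, which proves the claim.

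Let $u_j$ be this vertex. Grow $W_j$ from $u_j$ along arcs inside $Q(u_j)$, one vertex at a time, until $\mu(W_j^+\sm R)\ge D$. Each step adds at most $\Delta$, so the final value is at most $2\Delta$. This completes the construction.

Label $W=W_1\cup\dots\cup W_\ell$. Let $F_j=H_j^+$, where $H_j$ is the set reachable from $u_j$ inside $W$. A single formula defines $F_j$ from $u_j$. No arc goes from $W_i$ to $W_j$ for $i<j$, so $W_j^+\subseteq F_j\subseteq R_j$. Hence $F_j\sm F_i\supseteq W_j^+\sm R_{j-1}$ for $i<j$. This contradicts Lemma~\ref{lem:far}.
\end{proof}

\section{Counting Types Across a Cut}\label{sec:types}

\subsection{Types}

Fix constants $s,m\ge1$. An $s$-tuple $\bar Y$ of subsets of $X$ gives each vertex of $X$ a colour in $\{0,1\}^s$. The \emph{type of level $0$}, written $\tp_0(X,\bar Y)$, records
\begin{enumerate}[i)]
\item which colours occur in each class of $X$,
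\item which pairs of colours are joined by an edge of $G[X]$, and
\item the number of vertices of each colour, modulo $m$.
\end{enumerate}
For $1\le i\le s$ and a tuple $\bar Y$ of $s-i$ subsets of $X$, let
\[ \tp_i(X,\bar Y)=\{\tp_{i-1}(X,\bar YY'):Y'\subseteq X\}. \]
We refer to such tuples as \emph{colourings} too. Let $\nu(X)$ be the total number of types of all levels that colourings of $X$ have. The \emph{weight} of $X$ is $w(X)=\log_2\nu(X)$.

Let $X$ and $X'$ be disjoint. Every class of $X$ or $X'$ lies in a class of $X\cup X'$. A class of $X$ and a class of $X'$ are joined by all edges or by none. So the level-$0$ type of a colouring of $X\cup X'$ is a function $\sigma\oplus\sigma'$ of the types $\sigma,\sigma'$ of its two restrictions. The same holds at higher levels, with
\begin{equation}\label{eq:oplus}
\sigma\oplus\sigma'=\{\xi\oplus\xi':\xi\in\sigma,\ \xi'\in\sigma'\}.
\end{equation}
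Consequently $w(X\cup X')\le w(X)+w(X')$ for disjoint sets.

There is a constant $\eta=\eta(s,m)$ such that, for every $x\ge0$, at most $\exp_\eta(x)$ types of all levels can be formed over a given family of at most $2^x$ classes. In particular,
\begin{equation}\label{eq:tower}
w(X)\le\exp_\eta(\rho(X)).
\end{equation}

For the rest of this section $G$ is $g$-tame, and $k=g^{O(1)}$ is a positive upper bound on $\rw(G)$. Put $h=\eta+2$, and let $r\ge2$ be least with $\exp_{h-1}(r)\ge g^2$. Put
\[
t_j=3r\cdot6^{h-j}\quad(0\le j\le h),\qquad f_0=\exp_\eta(6t_0).
\]
Then $f_0\le g^{O(1)}$. Indeed, if $r$ exceeds a suitable constant, then $6t_0\le2^{r-1}$, and so $f_0\le\exp_{h-1}(r-1)<g^2$. Otherwise $f_0$ is bounded by a constant. Below, $t$ always denotes an integer with $r\le t\le t_0$.

\subsection{Solid sets}

\begin{definition}
A set $U$ is \emph{$t$-solid} if $\rho(U)>6t$ and every $Y\subseteq V$ with $\rho(Y)<t$ satisfies $\rho(U\cap Y)\le2t$ or $\rho(U\sm Y)\le2t$.
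\end{definition}

\begin{lemma}\label{lem:solid}
Let $U$ be $t$-solid, and let $S\subseteq U$ with $\kappa_U(S)>2t$.
\begin{enumerate}[a)]
\item The family $\cT_U=\{Y:\rho(Y)<t,\ \rho(U\cap Y)\le2t\}$ is a tangle of order $t$, and $\mu(S)=t$ in it.
\item If $U\subseteq X$ and $\kappa_X(U)\ge3t$, then $\kappa_X(S)\ge t$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Solidity gives the first tangle property. If three members covered $V$, then $\rho(U)\le6t$. If $V\sm\{v\}$ were a member, then $\rho(U)\le2t+1$. Both are impossible. A member $Y\supseteq S$ would give $\kappa_U(S)\le\rho(U\cap Y)\le2t$, so $\mu(S)=t$.

b) Suppose that $S\subseteq Y\subseteq X$ and $\rho(Y)<t$. Then $\rho(U\cap Y)>2t$, so $\rho(U\sm Y)\le2t$. The set $Y\cup(U\sm Y)$ lies between $U$ and $X$ and has cut-rank less than $3t$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:pack}
Let $q\ge1$, $f\ge f_0$ and $k'=\rho(X)+2k$. If $w(X)>4qk'f$, then $X$ contains $q$ pairwise disjoint $t$-solid sets $U$, each with
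\[ \rho(U)\le k',\qquad\kappa_X(U)\ge3t,\qquad w(U)>f. \]
\end{lemma}

\begin{proof}
Call a subset of $X$ with these properties a \emph{piece}. Call a subset of $X$ \emph{plain} if it contains no piece. Subsets of plain sets are plain. Suppose that there are no $q$ disjoint pieces. By~\eqref{eq:tower} we have $\rho(X)>0$, so $n\ge2$.

We first partition $X$ into at most $4q$ plain sets of cut-rank at most $k'$. Process a rank-decomposition of width at most $k$ from the leaves up. Mark a node $y$ if $X\cap V_y$ contains a piece that avoids $V_z$ for all marked proper descendants $z$ of $y$. The pieces found at different nodes are disjoint, so fewer than $q$ nodes are marked. No leaf is marked. Add the root to the marked nodes and close the result under lowest common ancestors. This gives a set $K$ of at most $2q$ internal nodes.

For each child $y$ of a node of $K$, form the set $(X\cap V_y)\sm V_z$, where $z$ is the topmost node of $K$ in the subtree of $y$. If there is no such node, form $X\cap V_y$. These sets partition $X$ and have cut-rank at most $k'$. They are plain: if $y\in K$ the set is empty, and otherwise $y$ was not marked.

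Put $\Phi(U)=\max(\rho(U)-2t,1)$. Among all partitions of $X$ into nonempty plain sets of cut-rank at most $k'$, choose one with the least sum of $\Phi$. This sum is at most $4qk'$, so there are at most $4qk'$ parts. Some part $U$ therefore has $w(U)>f$. By~\eqref{eq:tower}, $\rho(U)>6t$.

The set $U$ is $t$-solid. Otherwise there is $Y$ with $\rho(Y)<t$ such that $U\cap Y$ and $U\sm Y$ both have cut-rank above $2t$. By~\eqref{eq:cut}, both have cut-rank less than $\rho(U)$, and
\[ \Phi(U\cap Y)+\Phi(U\sm Y)\le\rho(U)+2(t-1)-4t<\Phi(U). \]
Splitting $U$ would improve the partition.

Since $U$ is plain, it is not a piece, and so $\kappa_X(U)<3t$. Choose $Y$ with $U\subseteq Y\subseteq X$ and $\rho(Y)=\kappa_X(U)$. Every subset of $Y$ has $\kappa_X<3t$, so $Y$ is plain. Also $\rho(Y)<\rho(U)$ and $\Phi(Y)<\Phi(U)$. For every other part $P$ we have $U\subseteq Y\sm P\subseteq X$, and hence $\rho(Y\sm P)\ge\rho(Y)$. By~\eqref{eq:posi}, $\rho(P\sm Y)\le\rho(P)$. Thus $Y$ and the nonempty sets $P\sm Y$ form a better partition, a contradiction.
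\end{proof}

\subsection{Definable dissections}

The sets found in Lemma~\ref{lem:pack} need not form a definable family. We now separate some of them from each other, at the cost of breaking them into blocks.

\begin{definition}
A \emph{dissection} of $X$ is a partition of $X$ into \emph{blocks} for which there is a map $\rep\colon X\to V\sm X$, constant on each class of $X$, such that
\[ M[u,v]=M[\rep(u),v]\qquad\text{whenever $u,v\in X$ lie in different blocks.} \]
It is \emph{definable} if the relation of lying in a common block is definable.
\end{definition}

The adjacency of two vertices in different blocks depends only on their classes in $X$. It follows that the classes of a union of blocks are its nonempty intersections with the classes of $X$. We may therefore regard the types of all blocks, and of their unions, as types over the classes of $X$.

Let $C$ be a block and $Y\subseteq X$. Every row of $M[C\cap Y,Y\sm C]$ is a row of $M[V\sm Y,Y\sm C]$. The remaining columns of the cut around $C\cap Y$ lie in $V\sm Y$. Hence $\rho(C\cap Y)\le2\rho(Y)$. In particular,
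\begin{equation}\label{eq:block}
\rho(C)\le2\rho(X),\qquad\text{and}\qquad\kappa_X(S)\ge\kappa_C(S)/2\quad\text{for }S\subseteq C.
\end{equation}

The use of sample vertices to cancel the edges between sets is borrowed from work on flips in monadically stable classes~\cite{DMST23}. Lemma~\ref{lem:rows} lets us do it with polynomial loss.

\begin{lemma}\label{lem:dissect}
For every $k'\ge1$ there is $q\le(g+k')^{O(1)}$ with the following property. Among any $q$ disjoint nonempty sets $X_1,\dots,X_q$ of cut-rank at most $k'$, one can choose $b$ sets and a dissection of each. One fixed formula defines the blocks of all these dissections, using three labels contained in $X_1\cup\dots\cup X_q$.
\end{lemma}

\begin{proof}
Put $p=dk'+1$ and $\epsilon=1/(8pb)$. Let $\Omega$ contain one vertex from each class of each $X_i$. For $u\in X_i$, let $\hat u\in\Omega$ represent its class. By~\eqref{eq:classes}, $|\Omega|\le qp$.

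Say that $X_j$ \emph{distinguishes} $u$ and $u'$ if both lie outside $X_j$ and they have different neighbours in $X_j$. Call two vertices of $\Omega$ \emph{far} if more than $\epsilon q$ of the sets distinguish them. Sample $\lfloor(2/\epsilon)\ln(qp)\rfloor+1$ indices independently and uniformly. A given far pair is distinguished by none of the sampled sets with probability less than $(qp)^{-2}$. So there is an index set $J$ with
\[ |J|\le16pb\ln(qp)+1 \]
such that every far pair is distinguished by some $X_j$ with $j\in J$.

Let $R=\Omega\cap\bigcup_{j\in J}X_j$. Two vertices of $\Omega\sm R$ with the same neighbours in $R$ are not far. Indeed, if $v\in X_j$ is adjacent to exactly one of them and $j\in J$, then so is $\hat v\in R$. Let $R'\subseteq\Omega\sm R$ contain one vertex for each neighbourhood in $R$ that occurs in $\Omega\sm R$. By~\eqref{eq:classes} applied to $V\sm R$, we have $|R'|\le dp|J|+1$. Taking $q=(dpb)^c$ for a large absolute constant $c$ ensures that $|J|+|R'|\le q/2$ and $q\ge4b$.

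Let $J'$ be the set of indices $i$ for which $X_i$ avoids $R\cup R'$. Then $|J'|\ge q/2$. For $i\in J'$ and $u\in X_i$, let $\rep(u)$ be the vertex of $R'$ with the same neighbours in $R$ as $u$. This map is constant on the classes of $X_i$, and $\hat u$ and $\rep(u)$ are not far.

Draw an arc from $i\in J'$ to $j\in J'$ if $X_j$ distinguishes $\hat u$ and $\rep(u)$ for some $u\in X_i$. Every out-degree is at most $p\epsilon q=q/(8b)$. The underlying graph is therefore $q/(4b)$-degenerate, and it has an independent set of size at least
\[ \frac{q/2}{q/(4b)+1}\ge b. \]
Choose $b$ independent indices, and let $X^*$ be the union of their sets. If $u$ and $v$ lie in different chosen sets, then $M[u,v]=M[\hat u,v]=M[\rep(u),v]$.

Join distinct $u,v\in X^*$ if $M[u,v]\ne M[\rep(u),v]$ or $M[v,u]\ne M[\rep(v),u]$. Every component of this graph lies in one chosen set, and the components dissect each chosen set. They are definable from the labels $X^*$, $R$ and $R'$.
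\end{proof}

The next lemma says that a solid set cannot have much larger weight than all of its blocks. Its proof orders vertices along a depth-first search tree, a standard source of definable orders (see~\cite{BC14}). It ends with a threshold argument of the kind used in~\cite{Lam12,GH15}.

\begin{lemma}\label{lem:blocks}
Let $X$ be $t$-solid, with a definable dissection in which every block has weight at most $f$, where $f\ge1$. Then $w(X)\le(g+\rho(X))^{O(1)}\cdot f$.
\end{lemma}

\begin{proof}
Put $p=d\rho(X)+1$ and $\Lambda=p+p\,b^h(f_0+1)$.

\medskip\noindent\emph{Step 1: for every $i$, there are no $\Lambda$ blocks with colourings of pairwise distinct types of level $i$.}

Suppose that there are, and record their colourings by labels. Consider the bipartite graph between these blocks and the classes of $X$, in which a block is adjacent to the classes it meets. Take a depth-first search forest whose roots are classes. There are at most $p$ classes, and every block that is not a leaf has a class as a child. So at most $p$ blocks are not leaves. Hence there is a family $\mathcal C$ of $b^h(f_0+1)$ leaf blocks with a common parent.

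Let $\alpha_1,C_1,\alpha_2,\dots,C_{l-1},\alpha_l$ be the path from a root to this parent. All neighbours of a leaf in a depth-first search forest are its ancestors. So the blocks of $\mathcal C$ meet only the classes $\alpha_1,\dots,\alpha_l$. Give one label to a vertex of each $C_a\cap\alpha_a$, and another to a vertex of each $C_a\cap\alpha_{a+1}$. Blocks and classes are definable, so these labels define the successor relation on $\alpha_1,\dots,\alpha_l$. Its transitive closure defines their order.

We use this order to order the types over $\alpha_1,\dots,\alpha_l$. Write a type of level $0$ as a bit string. The string starts with one bit for each pair of a class and a colour, sorted by class and then by colour. A bounded number of further bits describe items ii) and iii) of the type. Compare these strings lexicographically. At higher levels, put $\sigma<\sigma'$ if the least element of $\sigma\sd\sigma'$ belongs to $\sigma'$.

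At each level, a formula can compare the types of two coloured blocks of $\mathcal C$. At level $0$ this follows from the definable order of the classes. At the next level, the elements of a type are reached by quantifying one more subset of its block, so the formula for the previous level can be used. The lengths of these formulas do not depend on $l$.

The blocks of $\mathcal C$ have distinct types, so we obtain a definable linear order on $\mathcal C$. For $0\le j\le h$, cut it into consecutive intervals of $b^j(f_0+1)$ blocks, and label the first block of each interval. The unions of these intervals are the nodes of a definable hierarchy of height $h$.

A set $Y\subseteq X$ with $\rho(Y)\le2t$ meets at most $2^{2t}$ classes of $X$. It therefore contains at most $\exp_\eta(2t)\le f_0$ blocks of $\mathcal C$. So every leaf $S$ of the hierarchy has $\kappa_X(S)>2t$. By Lemma~\ref{lem:solid}, $\mu(S)=t\ge r$ in $\cT_X$. Lemma~\ref{lem:address} now contradicts tameness.

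\medskip\noindent\emph{Step 2: the bound on $w(X)$.}

For each level $i$, choose a maximal family of coloured blocks with pairwise distinct types of level $i$. Call all chosen blocks \emph{exceptional}. By Step 1 there are at most $(s+1)\Lambda$ of them. Let $U$ be the union of the other blocks. By maximality, all colourings of all blocks in $U$ have, in total, at most $\Lambda$ types of each level.

Put $z_0=2$ and $z_{i+1}=\Lambda(z_i+m)$. Write $a\approx_ia'$ if $a=a'$, or if $a,a'\ge z_i$ and $a\equiv a'\pmod m$. This relation is preserved by sums. Suppose that two colourings of $U$ give each type of level $i$ to $\approx_i$-equivalent numbers of blocks. We claim that they give $U$ the same type of level $i$.

For $i=0$ this holds because adjacency between different blocks depends only on classes. For the step to $i+1$, add a set to the first colouring. Consider a type $\sigma$ of level $i+1$, originally held by $a$ blocks in the first colouring and by $a'$ blocks in the second. The added set distributes the $a$ blocks among the at most $\Lambda$ elements of $\sigma$, in numbers $a_1,a_2,\dots$.

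We find numbers $a'_j\approx_ia_j$ with sum $a'$. If $a=a'$, take $a'_j=a_j$. Otherwise $a,a'\ge z_{i+1}$, so some $a_j$ is at least $z_i$. Reduce every $a_j\ge z_i$ by a multiple of $m$ into the interval $[z_i,z_i+m)$. The sum is now less than $a'$ and congruent to $a'$ modulo $m$. Add the difference to one of the entries that are at least $z_i$.

Each block of type $\sigma$ can realize each element of $\sigma$. So we can add a set to the second colouring that realizes the numbers $a'_j$, for all $\sigma$ at once. By induction, the two extended colourings have the same type of level $i$. By symmetry, the claim follows.

Thus $\nu(U)\le(s+1)(z_s+m)^\Lambda$, and so $w(U)\le\Lambda^{O(1)}$. Finally, $w(X)\le w(U)+(s+1)\Lambda f$, and $\Lambda\le(g+\rho(X))^{O(1)}$.
\end{proof}

\subsection{From many types to a hierarchy}

In the next lemma it matters that all parameters lie inside $X$. This is what allows us to apply it to many blocks at once.

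\begin{lemma}\label{lem:induct}
For every $j\le h$ there are a constant $c_j$ and formulas $\chi_{j,i}(x,y,X,\bar P)$, $0\le i\le j$, depending only on $s$ and $m$, with the following property. Every set $X$ with $w(X)>(g+\rho(X))^{c_j}$ contains a hierarchy of height $j$ such that
\begin{enumerate}[a)]
\item every leaf $S$ has $\kappa_X(S)\ge t_j$, and
\item for some tuple $\bar P$ of subsets of $X$, each $\chi_{j,i}$ defines the nodes of level $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $c_0$ with $g^{c_0}\ge f_0$. If $w(X)>f_0$, then $\kappa_X(X)=\rho(X)>t_0$ by~\eqref{eq:tower}. So $X$ itself is the required leaf.

For the step from $j$ to $j+1$, put $t=t_{j+1}$ and $k'=\rho(X)+2k$. Take $q$ from Lemma~\ref{lem:dissect}. Let $f'=(g+2k')^{c_j}$. Let $f\ge f_0$ be at least the bound of Lemma~\ref{lem:blocks} for sets of cut-rank at most $k'$ with blocks of weight at most $f'$. All these numbers are at most $(g+\rho(X))^{O(1)}$. We can therefore choose $c_{j+1}$ with $(g+\rho(X))^{c_{j+1}}\ge4qk'f$.

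Lemma~\ref{lem:pack} gives $q$ disjoint $t$-solid subsets of $X$. Lemma~\ref{lem:dissect} selects $b$ of them, say $U_1,\dots,U_b$, and dissects them. Since $w(U_a)>f$, Lemma~\ref{lem:blocks} shows that $U_a$ has a block $C_a$ with $w(C_a)>f'$. By~\eqref{eq:block}, $\rho(C_a)\le2k'$. So, by induction, each $C_a$ contains a hierarchy of height $j$, defined with parameters $\bar P_a$ inside $C_a$. Together these form a hierarchy of height $j+1$.

A leaf $S\subseteq C_a$ has $\kappa_{C_a}(S)\ge t_j=6t$. By~\eqref{eq:block}, $\kappa_{U_a}(S)\ge3t$. Since $\kappa_X(U_a)\ge3t$, Lemma~\ref{lem:solid}\,b) gives $\kappa_X(S)\ge t$. This proves a).

For b), take as parameters the three labels of Lemma~\ref{lem:dissect}, the set $Z=C_1\cup\dots\cup C_b$, and the componentwise union $\bar P^*$ of the tuples $\bar P_a$. All of them lie in $X$. For $i\le j$, let $\chi_{j+1,i}$ say that some block $C\subseteq Z$ satisfies $\chi_{j,i}(x,y,C,\bar P^*\cap C)$. The node of level $j+1$ is the union of the nodes of level $j$.
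\end{proof}

\begin{theorem}\label{thm:types}
For all $s$ and $m$ there are $N$ and $c$ such that every graph $G$ and every set $X\subseteq V(G)$ satisfy
\[ w(X)\le\big(\gamma_N(G)+1+\rho(X)\big)^c. \]
\end{theorem}

\begin{proof}
The height $h$ depends only on $s$ and $m$, and hence so do all formulas constructed above. Choose $N$ accordingly, and put $g=\gamma_N(G)+1$. Then $G$ is $g$-tame.

Let $k'=\rho(X)+2k$ and $f=\max\{f_0,(g+k')^{c_h}\}$. It suffices to show that $w(X)\le4k'f$. Suppose not. Lemma~\ref{lem:pack}, with $q=1$ and $t=r$, gives an $r$-solid set $U$ with $w(U)>(g+\rho(U))^{c_h}$. By Lemma~\ref{lem:induct}, $U$ contains a definable hierarchy of height $h$ whose leaves $S$ have $\kappa_U(S)\ge t_h=3r$. By Lemma~\ref{lem:solid}\,a), they have $\mu(S)=r$ in $\cT_U$. This contradicts Lemma~\ref{lem:address}.
\end{proof}

\section{The Main Theorem}\label{sec:main}

\begin{theorem}[cf.\ Theorem~\ref{thm:algI}]\label{thm:alg}
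There is an algorithm that, given a labeled graph $(G,\lambda)$ and a \CMSO\ sentence $\varphi$, decides whether $(G,\lambda)\models\varphi$ in time $2^{(\gamma_N(G)+1)^c}n^{O(1)}$. The constants $N$ and $c$ depend only on $\varphi$, and the exponent of $n$ is absolute.
\end{theorem}

\begin{proof}
Replace vertex variables by set variables restricted to singletons, and bring $\varphi$ into the form
\[ Q_{a+1}Y_{a+1}\cdots Q_sY_s\ \psi(Y_1,\dots,Y_s). \]
Here $Y_1,\dots,Y_a$ are the labels. The formula $\psi$ is a Boolean combination of atoms saying that $Y_i\subseteq Y_j$, that some edge joins $Y_i$ and $Y_j$, or that $|Y_i|$ has a given residue modulo a common modulus $m$. The truth of $\psi$ is determined by the type of level $0$ of $V$. So the truth of $\varphi$ can be read from $\tp_{s-a}(V,Y_1,\dots,Y_a)$.

Apply Theorem~\ref{thm:OS} for $k=1,2,\dots$ until it returns a rank-decomposition. Put $g=\gamma_N(G)+1$, with $N$ large enough for Proposition~\ref{prop:rw} and Theorem~\ref{thm:types}. By Proposition~\ref{prop:rw}, this takes time $2^{g^{O(1)}}n^{O(1)}$, and the width is $g^{O(1)}$.

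Process the decomposition from the leaves up. At a node $y$, list the types of all levels that colourings of $V_y$ have, and record the type of the input labeling. Store a type of level $i+1$ as a set of pointers into the list for level $i$.

Suppose that $y$ has children $y'$ and $y''$. Their colourings can be chosen independently, so the types at $y$ are exactly the types $\sigma'\oplus\sigma''$ with $\sigma',\sigma''$ in the children's lists at the same level. We tabulate $\oplus$ directly at level $0$, and by~\eqref{eq:oplus} at the higher levels, removing duplicates as we go. Apart from a factor depending on $\varphi$, the cost is polynomial in $n$, $\nu(V_{y'})$ and $\nu(V_{y''})$. By Theorem~\ref{thm:types}, the last two numbers are at most $2^{g^{O(1)}}$. Since $g\ge2$, factors depending on $\varphi$ can be absorbed in $c$.
\end{proof}

The matching lower bound is the easy direction. As in~\cite{GHLORS14}, non-uniformity supplies the host graph and its labeling.

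\begin{proposition}\label{prop:lower}
For every $N$ there is a \CMSO\ sentence $\varphi_N$ with the following property. For every graph $G$, a circuit that maps the labelings $\lambda$ of $G$ to the truth value of $(G,\lambda)\models\varphi_N$ can be turned, by fixing and identifying inputs, into a circuit for 3-colourability of graphs on $\gamma_N(G)$ vertices.
\end{proposition}

\begin{proof}
Up to renaming, there are finitely many interpretations of size at most $N$. Additional labels can select one of them. So a single interpretation $I$ produces the $g\times g$ grid from $G$, where $g=\gamma_N(G)$, under a suitable fixed labeling.

Label the diagonal, the odd rows and the odd columns of this grid. Then lying in the same row, and lying in the same column, are definable by connectivity. Given a graph $H$ on $\{1,\dots,g\}$, put one more label on position $(i,j)$ exactly when $ij\in E(H)$. Join two diagonal vertices if the row of one meets the column of the other in a position with this label. This defines $H$. Let $\varphi_N$ be the translation of the \MSOi\ sentence for 3-colourability through this interpretation and $I$. Every bit of the labeling is either fixed or an entry of the adjacency matrix of $H$.
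\end{proof}

\begin{theorem}[cf.\ Theorem~\ref{thm:mainI}]\label{thm:main}
Let $\cG$ be any class of graphs, and consider the following statements.
\begin{enumerate}[a)]
\item Every \CMSO\ sentence can be evaluated on labeled graphs from $\cG$ in quasi-polynomial time.
\item For every $N$, the function $\gamma_N$ is poly-logarithmically bounded on $\cG$.
\item For every interpretation $I$, the function $G\mapsto\max_\lambda\rw((G,\lambda)^I)$ is poly-logarithmically bounded on $\cG$.
\end{enumerate}
Statements b) and c) are equivalent, and they imply a). Under SCH, all three are equivalent.
\end{theorem}

\begin{proof}
Statement b) implies a) by Theorem~\ref{thm:alg}. It implies c) by~\eqref{eq:compose} and Proposition~\ref{prop:rw}. Statement c) implies b) because the $g\times g$ grid has rank-width $g-1$~\cite{Jel10} and there are finitely many interpretations of each size.

Suppose that a) holds and that b) fails for $N$. There is a constant $a$ such that $\varphi_N$ can be evaluated on $\cG$ in time $2^{(2+\log n)^a}$. For every $c$ there is $G\in\cG$ with
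\[ g=\gamma_N(G)>(2+\log n)^c\ge2^c. \]
Convert the algorithm into a circuit, fix the graph $G$, and apply Proposition~\ref{prop:lower}. We obtain a circuit of size $2^{O(g^{a/c})}$ for 3-colourability of $g$-vertex graphs. As $c$ is arbitrary, this contradicts SCH.
\end{proof}

\begin{remark}\label{rem:dense}
Suppose that the witnesses are dense in the sense of~\cite{GHLORS14}. That is, for some $N$, every $c$ and every $g$, there is $G\in\cG$ with $\gamma_N(G)\ge g$ and $n=O(2^{g^{1/c}})$. Padding with isolated vertices, the last proof then gives small circuits at all input lengths. So in this case the usual non-uniform ETH suffices to refute a).
\end{remark}

\section{Extending the Main Theorem}\label{sec:ext}

\subsection{Edge-set quantification}

For \MSOii\ we can do without counting altogether. Let $G^\bullet$ be obtained from $G$ by subdividing every edge once, with a label for the original vertices. Then \MSOii\ on $G$, with labels on vertices and edges, is \MSOi\ on $G^\bullet$. Let $\gamma^\bullet_N(G)$ be the grid capacity of $G^\bullet$ with respect to interpretations \emph{without counting}.

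\begin{theorem}\label{thm:mso2}
Every \MSOii\ sentence can be evaluated on vertex- and edge-labeled graphs in time $2^{(\gamma^\bullet_N(G)+1)^c}n^{O(1)}$, where $N$ and $c$ depend only on the sentence.

Under SCH, a graph class admits quasi-polynomial model-checking for every \MSOii\ sentence, on its vertex- and edge-labeled graphs, if and only if every $\gamma^\bullet_N$ is poly-logarithmically bounded on it.
\end{theorem}

\begin{proof}
We repeat Sections~\ref{sec:types} and~\ref{sec:main} in $G^\bullet$, with $m=1$ and $g=\gamma^\bullet_N(G)+1$. The formulas built there use no counting. They rely on Section~\ref{sec:key} only through Proposition~\ref{prop:rw}, statement~\eqref{eq:classes} and Lemma~\ref{lem:address}. We prove these three without counting.

\emph{Rank-width.} A $g\times g$ grid minor of $G$ is definable in $G^\bullet$: label the edges of spanning trees of the branch sets, one vertex of each branch set, and one edge for each edge of the grid. So $G$ has no such minor. By the polynomial grid theorem~\cite{CC16}, every graph without a $g\times g$ grid minor has tree-width $g^{O(1)}$. Subdividing edges does not increase the tree-width, and rank-width is at most tree-width plus one~\cite{Oum08}. Hence $\rw(G^\bullet)\le g^{O(1)}$.

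\emph{Classes.} Given $X$, choose a set $B$ of $\rho(X)$ columns spanning the column space of its cut matrix. The classes of $X$ are determined by neighbourhoods in $B$. At most $2|B|$ vertices are adjacent to a subdividing vertex in $B$. Any other nonempty neighbourhood in $B$ is a single vertex, or the two ends of an edge of $G$. A subgraph of $G$ on at most $|B|$ vertices has at most $\tw(G)|B|$ edges. So~\eqref{eq:classes} holds with $d=\tw(G)+3\le g^{O(1)}$.

\emph{Addresses.} Let $\link(A,B)$ now say that there are $|A|$ vertex-disjoint paths from $A$ to $B$. This is expressible with an edge-set quantifier. On graphs of bounded degeneracy, edge-set quantifiers can be eliminated~\cite{Cou03}, and $G^\bullet$ is $2$-degenerate. Clearly $\link(A,B)$ implies $|A|\le|B|$.

If $\link(A,B)$ fails, Menger's theorem gives a set $K$ of fewer than $|A|$ vertices meeting all paths from $A$ to $B$. Let $Y$ consist of $K\sm B$ and the vertices reachable from $A\sm K$ in $G^\bullet-K$. Then $Y$ contains $A$ and avoids $B$, and every edge leaving $Y$ meets $K$. So $\kappa(A,B)\le|K|<|A|$. By the proof of Lemma~\ref{lem:matroid}, $\link$ again compares the sizes of disjoint independent sets. This is the only property of $\link$ used in Lemma~\ref{lem:address}.

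Finally, the sentence of Proposition~\ref{prop:lower} uses counting only if the interpretations do.
\end{proof}

\subsection{Polynomial time}

For polynomial time, our bounds locate the threshold up to a power of $\log n$.

\begin{corollary}\label{cor:poly}
Let $\cG$ be a class of graphs.
\begin{enumerate}[a)]
\item If $\gamma_N(G)\le(\log n)^{o(1)}$ on $\cG$ for every $N$, then \CMSO\ model-checking on labeled graphs from $\cG$ takes time $f(\varphi)\cdot n^{O(1)}$ for some function $f$.
\item Assume that 3-colourability of $g$-vertex graphs needs circuits of size $2^{\Omega(g)}$ for all large $g$. If some $\gamma_N$ is not $O(\log n)$ on $\cG$, then $\varphi_N$ cannot be evaluated on labeled graphs from $\cG$ in polynomial time.
\end{enumerate}
\end{corollary}

\begin{proof}
In a), the factor $2^{(\gamma_N(G)+1)^c}$ of Theorem~\ref{thm:alg} is at most $n$ once $n$ exceeds a bound depending on $\varphi$. In b), a polynomial-time algorithm and Proposition~\ref{prop:lower} would give circuits of size $2^{o(g)}$ for infinitely many $g$.
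\end{proof}

The function $f$ in a) is computable if the rates of convergence in the hypothesis are.

\section{Implications for Width Measures}\label{sec:width}

One motivation of~\cite{GHLORS14} was to limit the search for new width measures that support a meta-theorem for monadic second-order logic. The limits obtained there require monotonicity under subgraphs or subdigraphs. For undirected graphs and \CMSO, we can drop every such condition. Call a graph parameter $\delta$ \emph{powerful} if each class $\{G:\delta(G)\le a\}$ satisfies statement a) of Theorem~\ref{thm:main}.

\begin{corollary}
Under SCH, a parameter $\delta$ is powerful if and only if every $\gamma_N$ is poly-logarithmically bounded on each class $\{G:\delta(G)\le a\}$. In that case the algorithm of Theorem~\ref{thm:alg} runs in quasi-polynomial time on each of these classes, for every fixed sentence.
\end{corollary}

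This is Theorem~\ref{thm:main} applied to each class. It shows that, at the level of quasi-polynomial time, no powerful measure needs an algorithm or a decomposition of its own.

The algorithm also adapts to interpretations. If $H=(G,\lambda)^I$, then by~\eqref{eq:compose} its running time on $H$ is bounded in terms of the grid capacity of $G$. It does not need to be given $G$.

\section{Concluding Remarks}\label{sec:concl}

All the lower bounds discussed in the introduction work by encoding hard instances in grids or grid-like structures. Our results show that this method is complete at the poly-logarithmic scale: where no interpretation defines a large grid, an algorithm exists. We have not settled three finer questions.

First, the characterization is exact for quasi-polynomial time, but not for polynomial time. Corollary~\ref{cor:poly} leaves open the range between $(\log n)^{o(1)}$ and $\log n$. Closing it would need a measure that agrees with the logarithm of the number of types up to a constant factor.

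Second, on dense graphs our interpretations use parity, in Lemmas~\ref{lem:link} and~\ref{lem:rows}. The algorithm covers plain \MSOi, but for a class that fails our condition, the hard sentence that we construct may use parity. Removing it from Proposition~\ref{prop:rw} would amount to a quantitative form of Seese's conjecture (see~\cite{CO07,Sie26}), which we do not attempt here.

Third, the lower bound uses labels. The algorithm applies to unlabeled graphs as well, but an unlabeled class can be easy merely because it contains few graphs of each size. It would be interesting to know the right condition for unlabeled hereditary classes.

\end{document}
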